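\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bo}{\partial M}
\newcommand{\pa}{\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}

\title{Stable local boundary rigidity with two convex directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the distances between boundary points near $p$ determine a Riemannian metric near $p$, up to isometry, as soon as the second fundamental form at $p$ has two positive eigenvalues. The other eigenvalues may have any sign, the conformal class need not be known, and the determination is H\"older stable. For surfaces we prove uniqueness at a strictly convex point by a separate argument, which also gives local injectivity of the geodesic X-ray transform for smooth metrics.
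\end{abstract}

\maketitle

\section{Introduction and main results}

In travel time tomography one looks for the wave speed in a body, given the times that waves take to pass between points of its surface. An anisotropic body is modeled by a Riemannian manifold with boundary $(M,g)$ of dimension $n$. The travel time is then the distance $d$, the infimum of the lengths of curves in $M$. Diffeomorphisms fixing $\bo$ do not change $d|_{\bo\times\bo}$, and the \emph{boundary rigidity problem} asks whether this is the only ambiguity. Michel \cite{Mi} conjectured that it is for simple manifolds. This is known for surfaces \cite{PU}, within a conformal class \cite{MR}, and near generic simple metrics \cite{SU}.

We are concerned with partial data: $d$ is known only for pairs of boundary points close to some $p\in\bo$. Stefanov, Uhlmann and Vasy \cite{SUV16} proved that such data determine a conformal factor near $p$, with H\"older stability, if $n\ge3$ and $\bo$ is strictly convex at $p$ for both metrics being compared. In \cite[Theorem~1.1]{SUV21} they extended the uniqueness statement to general metrics, under the same hypotheses. Local rigidity of surfaces at a convex point is stated in the preprint \cite{AL}. Under weaker convexity assumptions, what was known to be determined is the Taylor series of the metric at the boundary \cite{LSU,Z}.

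Let $\II$ be the second fundamental form of $\bo$, viewed as a quadratic form and positive for a Euclidean ball. Objects related to a second metric $\tilde g$ carry a tilde.

\begin{theorem}\label{thm1}
Let $n\ge2$ and let $g,\tilde g$ be smooth metrics on $M$. Assume that at $p\in\bo$ the form $\II$ of $g$ has at least $\min(2,n-1)$ positive eigenvalues. If $d=\tilde d$ on $\bo\times\bo$ near $(p,p)$, then $g=\psi^*\tilde g$ near $p$, where $\psi$ is a diffeomorphism between neighborhoods of $p$ in $M$ fixing the boundary points. If moreover $g$ and $\tilde g$ are conformal, then $g=\tilde g$ near $p$.
\end{theorem}

Thus two convex directions replace the $n-1$ required in \cite{SUV16,SUV21}, and no convexity is assumed for $\tilde g$. For instance, the theorem applies at the origin to the saddle
\[
\{x_n\ge x_1^2+x_2^2-x_3^2-\dots-x_{n-1}^2\}\subset\R^n,\qquad n\ge4,
\]
which no strictly convex hypersurface supports there from outside.

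We state stability in boundary normal coordinates $(\rho,y)$. After a dilation, both metrics have the form
\begin{equation}\label{normal}
d\rho^2+g_{\alpha\beta}(\rho,y)\,dy^\alpha dy^\beta\quad\text{on } M=\{|(\rho,y)|<1,\ \rho\ge0\},
\end{equation}
with $p=0$ and $\II=-\frac12\pa_\rho g_{\alpha\beta}\,dy^\alpha dy^\beta$.

\begin{theorem}\label{thm2}
For $n\ge3$ there is $k=k(n)$, and for every $A>1$ there are $C,\mu>0$ and a neighborhood $U$ of $p$ in $M$, with the following property. Let $g,\tilde g$ be smooth metrics of the form \eqref{normal} with $C^k$ norms at most $A$ and eigenvalues at least $1/A$. Assume that $\II(\omega)\ge|\omega|^2/A$ for $\omega$ in some two-dimensional subspace of $T_p\bo$. Then, with $\Sigma=\{\rho=0,\ |y|<1/A\}$,
\[
\|g-\tilde g\|_{C^2(U)}\le C\,\|d-\tilde d\|^\mu_{C(\Sigma\times\Sigma)}.
\]
\end{theorem}

The estimate in \cite{SUV16} concerns conformal metrics that are a priori close. To our knowledge, Theorem~\ref{thm2} is the first stability estimate with local data for general metrics, even at a strictly convex point.

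For $n=2$ we claim no priority over \cite{AL} for Theorem~\ref{thm1}. Our proof is independent of that preprint, and it also solves the linearized problem.

\begin{theorem}\label{thm3}
Let $(M,g)$ be a smooth surface whose boundary is strictly convex at $p$. If $f\in C^\infty(M)$ integrates to zero over all geodesics near $p$ with endpoints on $\bo$, then $f=0$ near $p$.
\end{theorem}

\begin{corollary}\label{cor}
Let $(M,g)$ be a compact connected surface with strictly convex boundary which carries a smooth strictly convex function. Then the geodesic X-ray transform is injective on $C^\infty(M)$.
\end{corollary}

By \cite{BGL}, such a function exists if the surface is non-trapping. The analogue of Theorem~\ref{thm3} for $n\ge3$ is due to Uhlmann and Vasy \cite{UV}. On surfaces it was known for real-analytic metrics \cite{K}, see also \cite{JR}, and it fails if a general smooth weight is inserted \cite{B}.

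\begin{remark}
Some convexity is needed. If $\II$ is negative definite at $p$, short minimizing curves between boundary points lie in $\bo$, and the data do not see the interior. We leave open the case of exactly one positive eigenvalue when $n\ge3$, and we prove no stability estimate when $n=2$.
\end{remark}

The proofs in \cite{SUV16,SUV21} rest on a pseudo-linearization identity. For $n\ge3$ we use the true linearization, whose remainder is quadratic, together with interpolation, as \cite{SU} does for full data. The new step is an iteration in the parameter $\tau$ of an exponential weight. It absorbs the remainder even though the linear estimate loses derivatives and powers of $\tau$. The linear estimate adapts to a cone of directions the weighted normal operator of \cite{UV}, the weighted solenoidal gauge of \cite{SUV18} and the semiclassical scaling of \cite{V}.

For $n=2$ we use fiberwise holomorphic first integrals \cite{PU,SaU} and the complex structure that they define \cite{LM,BP,BMP}. The new step there is a unique continuation result, Proposition~\ref{ucp}.

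Section~\ref{s2} reduces the problem to a linear one with a quadratic error, and Section~\ref{s3} contains the linear estimate. Section~\ref{s4} completes the proofs for $n\ge3$. Surfaces are treated in Sections~\ref{s5} and~\ref{s6}.

\section{Reducing the non-linear problem to an almost linear one}\label{s2}

Let $g,\tilde g$ be as in Theorem~\ref{thm2}. In this section we allow $n\ge2$, and one direction $\omega_0$ with $\II(\omega_0)\ge|\omega_0|^2/A$ is enough. Extend both metrics across $\rho=0$ near $p$, in the form \eqref{normal} and with controlled norms. Set $f=\tilde g-g$, and let $\delta>0$ be an upper bound for $|d-\tilde d|$ on $\Sigma\times\Sigma$. We may assume that $\delta$ is small. Constants depend only on $n$, $A$ and the number of derivatives involved. We write $\delta^+$ for any quantity bounded in absolute value by $C\delta^\mu$ with such constants $C,\mu>0$.

We will use the interpolation inequality
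\begin{equation}\label{interp}
\|u\|_{C^l}\le C\|u\|_{C^0}^{1-l/m}\|u\|_{C^m}^{l/m},\qquad 0\le l\le m.
\end{equation}
It holds on a fixed ball or half-ball, and on all half-spaces with one constant.

A \emph{chord} is a $g$-geodesic segment with endpoints on $\bo$, contained in a small fixed neighborhood of $p$ in $M$. For a unit speed chord let $If(\gamma)=\int f(\dot\gamma,\dot\gamma)\,dt$.

\begin{lemma}\label{quad}
For every chord $\gamma$ of length $s$,
\[
|If(\gamma)|\le Cs^3\sup_\gamma(|f|+|\pa f|)^2+C\delta.
\]
\end{lemma}

\begin{proof}
Let $\tilde\gamma$, parameterized by $[0,s]$, be the short geodesic of the extended $\tilde g$ with the same endpoints $a,b$ as $\gamma$. It may leave $M$. Let $\tilde E(\sigma)=\int_0^s\tilde g(\dot\sigma,\dot\sigma)\,dt$. Since $\tilde\gamma$ minimizes in the extension and $\gamma\subset M$,
\[
\tilde E(\tilde\gamma)\le\tilde d(a,b)^2/s\le\tilde E(\gamma)=s+If(\gamma).
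\]
We have $d(a,b)=s$ and $\tilde d(a,b)\le Cs$, so the middle term is $s+O(\delta)$. Hence $|If(\gamma)|\le\tilde E(\gamma)-\tilde E(\tilde\gamma)+C\delta$.

Let $u=\gamma-\tilde\gamma$ and $L=\sup_\gamma(|f|+|\pa f|)$. Subtracting the geodesic equations gives $|\ddot u|\le C(|u|+|\dot u|+L)$. As $u(0)=u(s)=0$ and $s$ is small, $|u|+|\dot u|\le CsL$. Since $\tilde\gamma$ is a critical point of $\tilde E$,
\[
\tilde E(\gamma)-\tilde E(\tilde\gamma)\le C\int_0^s(|u|^2+|\dot u|^2)\,dt\le Cs^3L^2.\qedhere
\]
\end{proof}

The next lemma is a quantitative form of the result of \cite{Z}. For convex boundaries see \cite{LSU,SU}.

\begin{lemma}\label{jets}
Let $f_j=\pa_\rho^jf|_{\rho=0}$. For every $m$, if $k$ is large enough, then $\|f_j\|_{C^m}=\delta^+$ for $j\le m$ on a ball around $p$ in $\bo$. The ball does not depend on $m$.
\end{lemma}

\begin{proof}
By \eqref{interp} it suffices to bound $f_j(a)$ for $a\in\bo$ near $p$. Freezing coefficients gives $d(a,a+s\omega)=s|\omega|_g+O(s^2)$ for bounded tangential $\omega$, and likewise for $\tilde d$. Taking $s=\sqrt\delta$ we get $f_0=\delta^+$.

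Now let $\omega\in T_a\bo$ be $g$-unit with direction close to $\omega_0$, so that $\II(\omega)\ge c>0$. A quadratic form is controlled by its values on these $\omega$. Let $\sigma$ be the geodesic of $g|_{\bo}$ issued from $(a,\omega)$. Along $g$-geodesics,
\begin{equation}\label{rho}
\ddot\rho=\tfrac12\pa_\rho g_{\alpha\beta}\,\dot y^\alpha\dot y^\beta .
\end{equation}
Thus for small $s$ the function $\rho$ is concave on the geodesic from $a$ to $\sigma(s)$, which is therefore a chord. Recall that a curve of length $s$ and initial geodesic curvature $\kappa$ joins points at distance $s-\kappa^2s^3/24+O(s^4)$. Hence
\[
d(a,\sigma(s))=s-\II(\omega)^2s^3/24+O(s^4).
\]
For bounded $b\ge0$, the metric $\tilde g-2b\rho|dy|^2$ is at most $\tilde g$ in $M$. So its distance from $a$ to $\sigma(s)$, taken in the extension, is at most $d(a,\sigma(s))+\delta$. In this metric $\sigma|_{[0,s]}$ has length $s+\delta^+$ and initial squared curvature $(\widetilde\II(\omega)+b|\omega|^2)^2+\delta^+$. Therefore
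\[
\II(\omega)^2\le(\widetilde\II(\omega)+b|\omega|^2)^2+Cs+s^{-3}\delta^+ .
\]
Take for $s$ a small power of $\delta$. If $\widetilde\II(\omega)\le0$, a suitable $b$ makes the bracket vanish, which is impossible for small $\delta$. So $\widetilde\II(\omega)>0$, and $b=0$ gives $\widetilde\II(\omega)\ge\II(\omega)-\delta^+$. We can now exchange the two metrics, and we obtain $f_1=\delta^+$.

Let $j\ge2$ and assume the claim for smaller indices. On the chord above, whose length we now call $s$, we have $\rho=\frac12\II(\omega)t(s-t)+O(s^3)$ and $\dot\gamma=\omega+O(s)$. By Taylor's formula, with $c_j>0$,
\begin{equation}\label{taylor}
If(\gamma)=c_j\II(\omega)^jf_j(a)(\omega,\omega)\,s^{2j+1}+O(s^{2j+2})+\delta^+ .
\end{equation}
Also $|f|+|\pa f|\le Cs^{2j-2}+\delta^+$ on $\gamma$, so Lemma~\ref{quad} gives $|If(\gamma)|\le Cs^{4j-1}+\delta^+$. Since $4j-1\ge2j+2$, we find $|f_j(a)(\omega,\omega)|\le Cs+s^{-2j-1}\delta^+$. Again take for $s$ a small power of $\delta$.
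\end{proof}

\section{Linear analysis}\label{s3}

Let $n\ge3$ and let $g$ be as in Theorem~\ref{thm2}. We use the coordinates $z=(x,y)$, where $x=\rho+|y|^2/(4A)$. The Christoffel symbols in these coordinates satisfy $\Gamma^l_{xx}=0$, and
\[
Q(\omega):=\Gamma^x_{\alpha\beta}(0)\omega^\alpha\omega^\beta=\II(\omega)-|\omega|^2/(2A)
\]
is at least $|\omega|^2/(2A)$ on a two-dimensional subspace. We call symmetric tensors of the form $h_{\alpha\beta}dy^\alpha dy^\beta$ \emph{tangential}. Fix $m=8(n+3)$.

\begin{proposition}\label{lin}
If $k=k(n)$ is large and $x_0>0$ is small, there is $\tau_0\ge1$ with the following property. Let $h\in C^m(\R^n)$ be tangential and supported in $K=M\cap\{x\le2x_0\}$. Let $\cE(a)$ be the supremum of $|Ih|$ over the chords contained in $\{x\le a\}$. Then for $\tau\ge\tau_0$,
\[
\sup e^{-\tau x}|h|\le C\tau^n\Big(\sup_{0\le a\le x_0}e^{-\tau a}\cE(a)^{7/8}+e^{-\tau x_0/2}\Big).
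\]
Here $x_0$ and $\tau_0$ can be chosen depending only on $n$ and $A$, while $C$ also depends on a bound for $\|h\|_{C^m}$.
\end{proposition}

We use the following standard fact, which is proved by a dyadic decomposition in $|w|$ and the Sobolev continuity of pseudodifferential operators.

\smallskip
\noindent(K) \emph{Let $a(Z,r,\hat w)$ be smooth on $\R^n\times[0,\infty)\times S^{n-1}$. Assume that its derivatives up to an order depending on $n,s$ are bounded by $Le^{-cr}$. Then
\[
F\mapsto\int|w|^{1-n}a(Z,|w|,w/|w|)F(Z+w)\,dw
\]
maps $H^s(\R^n)$ to $H^{s+1}(\R^n)$ with norm at most $C_{n,s,c}L$. Its symbol equals the Fourier transform of $|w|^{1-n}a(Z,0,w/|w|)$ up to $O(|\zeta|^{-2})$ as $\zeta\to\infty$.}

\subsection{Rescaling and the model problem}
Let $\varphi$ be a cutoff equal to $1$ on the unit ball. For small $r>0$, replace $\Gamma$ by $\Gamma(0)+\varphi(z/r)(\Gamma-\Gamma(0))$. This is a symmetric connection on $\R^n$, unchanged for $|z|<r$, and still $\Gamma^l_{xx}=0$. Put
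\[
\eta=\tau^{-1/2},\qquad Z=(X,Y)=(x/\eta^2,\,y/\eta),\qquad T=t/\eta .
\]
With $\sigma_x=2$ and $\sigma_\alpha=1$, the Christoffel symbols in the coordinates $Z$ are
\[
\hat\Gamma^l_{ij}(Z)=\eta^{\sigma_i+\sigma_j-\sigma_l}\Gamma^l_{ij}(z).
\]
The exponent is zero for $\hat\Gamma^X_{\alpha\beta}$ and positive otherwise. Hence $\hat\Gamma$ differs by $O(r)+O_r(\eta)$, uniformly and with derivatives, from the \emph{model connection}, whose geodesics solve $\ddot X=-Q(\dot Y)$, $\ddot Y=0$.

Write velocities as $V=(\Lambda,\omega)$ and let $\mathcal C=\{V:Q(\omega)>0\}$. Let $Z(T)$ be the geodesic with initial data $(Z,V)$. In the original variables its initial velocity is $(\eta\Lambda,\omega)$. Fix $\vartheta\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. For $\chi\in C_0^\infty(\mathcal C)$ and small $t_0>0$, define on symmetric 2-tensors
\[
\cN_\chi F(Z)=\iint\chi(V)\,\vartheta(\eta T/t_0)\,e^{X(T)-X}F_{Z(T)}(\dot Z(T),\dot Z(T))\,dT\,dV .
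\]
On 1-forms let $D=e^{-X}d^se^X$, where $d^s$ is the symmetrized covariant derivative. Let $\cN^0_\chi$ and $D^0$ be the same operators for the model connection, with $\vartheta$ omitted. They commute with translations, and we denote their symbols by $\cN^0_\chi(\zeta)$ and $D^0(\zeta)$.

Given $\chi$, for small $r,t_0,\eta$ we have $\ddot x\le-c$ on the geodesics involved. Therefore, with another $c>0$,
\begin{equation}\label{conc}
X(T)-X\le C-cT^2,\qquad V\in\supp\chi,\quad|T|\le t_0/\eta .
\end{equation}

\begin{lemma}\label{pert}
The operator $\cN^0_\chi$ has the form in \textup{(K)}, with amplitude depending smoothly on $Q$. Given $\chi$, $s$ and $\epsilon>0$, we can choose $r$, then $t_0$, and then $\eta$ so small that
\[
\|\cN_\chi-\cN^0_\chi\|_{H^s\to H^{s+1}}\le\epsilon,\qquad\|\cN_\chi D\|_{L^2\to H^{s+1}}\le\epsilon .
\]
\end{lemma}

\begin{proof}
Substitute $u=TV$. With $w=\exp_Zu-Z$ and $E=\frac{d}{dt}\big|_{t=1}\exp_Z(tu)$,
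\begin{gather*}
\cN_\chi F(Z)=\int b(u)\,e^{w_X}F_{Z+w}(E,E)\,du,\\
b(u)=|u|^{-n-1}\int\chi\Big(\frac{u}{|u|S}\Big)\vartheta\Big(\frac{\eta|u|S}{t_0}\Big)\frac{dS}{|S|^{n+2}} .
\end{gather*}
On $\supp b$ the unscaled vector $v=(\eta^2u_X,\eta u_Y)$ has length $O(t_0)$, so $\exp$ is a diffeomorphism there. Write $\exp_zv=z+v+R_{ij}(z,v)v^iv^j$, where $R_{ij}$ is smooth and $R_{ij}(z,0)=-\frac12\Gamma_{ij}(z)$. Then
\[
w^l=u^l+\sum_{i,j}\eta^{\sigma_i+\sigma_j-\sigma_l}R^l_{ij}(z,v)\,u^iu^j ,
\]
and the inverse map $w\mapsto u$ is given by a formula of the same kind. For fixed $r$, both maps and their derivatives thus grow at most polynomially, uniformly in $Z$ and $\eta$. Moreover $|w|\le C(1+T^2)$, so \eqref{conc} gives $e^{w_X}\le Ce^{-c|w|}$ on the support. Changing variables from $u$ to $w$, we obtain the form in (K), with bounds uniform in $\eta$. The same computation applies to the model, where $w=(u_X-\frac12Q(u_Y),u_Y)$.

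Let $Q_z=(\Gamma^x_{\alpha\beta}(z))$. As $\eta\to0$, the difference between our amplitude and the model amplitude for $Q_z$ tends to zero with its derivatives, uniformly in $Z$ for bounded $w$. By the exponential bounds it tends to zero in the sense required in (K). The model amplitudes for $Q_z$ and $Q$ differ by $O(r)+O_r(\eta)$ in that sense. This proves the first estimate.

For $F=DW$ we have
\begin{equation}\label{pot}
e^{X(T)}F(\dot Z,\dot Z)=\frac{d}{dT}\big(e^{X(T)}W(\dot Z)\big).
\end{equation}
Integrate by parts in $T$, so that the derivative falls on $\vartheta$. The same substitutions show that the kernel of $\cN_\chi D$ is supported in $|w|\ge ct_0/\eta$ and is bounded, with its derivatives, by $Ce^{-c|w|}$. Schur's test gives the second estimate.
\end{proof}

The second convex direction is used only in the next lemma.

\begin{lemma}\label{model}
There are $c>0$ and finitely many $\chi_j\in C_0^\infty(\mathcal C)$ such that, for all $\zeta\in\R^n$, we have $|D^0(\zeta)W|\ge c\langle\zeta\rangle|W|$ and
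\[
\sum_j|\cN^0_{\chi_j}(\zeta)F|\ge c\langle\zeta\rangle^{-1}|F|\quad\text{whenever } D^0(\zeta)^*F=0 .
\]
\end{lemma}

\begin{proof}
Write $\zeta=(\xi,\xi')$. The $XX$ and $X\alpha$ components of $D^0(\zeta)W$ are
\[
(1+i\xi)W_X,\qquad\tfrac12\big((1+i\xi)W_\alpha+i\xi'_\alpha W_X\big).
\]
They determine $W$ and can be prescribed arbitrarily. The symbol $\langle\zeta\rangle^{-1}D^0(\zeta)$ extends continuously to the radial compactification of $\R^n$. At a point $\hat\zeta$ at infinity it is the injective map $W\mapsto i\,\mathrm{Sym}(\hat\zeta\otimes W)$. The first inequality follows by compactness.

By (K), $\langle\zeta\rangle\cN^0_\chi(\zeta)F$ also extends continuously. Its value at $\hat\zeta$ is computed from straight lines without weight, and equals
\[
2\pi\int_{\hat\zeta^\perp}\chi(V)F(V,V)\,dV .
\]
By compactness again, it suffices to prove the following at each point of the compactification: if $F$ is annihilated for all $\chi$, then $F$ is in the range of $\langle\zeta\rangle^{-1}D^0(\zeta)$.

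Let $\zeta$ be finite. By \eqref{pot} the range of $D^0(\zeta)$ is annihilated, so we may subtract an element of it and assume that $F$ is tangential. Then for all $V\in\mathcal C$,
\[
F(\omega,\omega)\int e^{(1+i\xi)(\Lambda T-Q(\omega)T^2/2)+iT\omega\cdot\xi'}\,dT=0 .
\]
The Gaussian integral is not zero, so $F=0$.

At infinity, $F(V,V)=0$ on $\hat\zeta^\perp\cap\mathcal C$. This set is open in $\hat\zeta^\perp$. It is not empty, because the plane on which $Q>0$ contains some $\omega\ne0$ with $(0,\omega)\perp\hat\zeta$. So $F$ vanishes on $\hat\zeta^\perp$, that is, $F=\mathrm{Sym}(\hat\zeta\otimes W)$ for some $W$.
\end{proof}

The same $\chi_j$ work, with uniform constants, for nearby $Q$. Since $Q$ ranges over a compact set determined by $A$, all choices below are uniform in $g$.

\subsection{Proof of Proposition~\ref{lin}}
Let $\cN=(\cN_{\chi_j})_j$ and $\cN^0=(\cN^0_{\chi_j})_j$. Let $s=n+2$ and write $\|\cdot\|_s$ for the norm of $H^s(\R^n_Z)$. Take $\epsilon$ small compared with the constants of Lemma~\ref{model}. Choose $r,t_0,\eta$ as in Lemma~\ref{pert}, and so that $\hat\Gamma$ is $\epsilon$-close to the model in $C^s$.

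Let $F\in H^s$ be tangential. The operator $(D^0)^*D:H^{s+1}\to H^{s-1}$ is a small perturbation of the isomorphism $(D^0)^*D^0$. So we can write $F=F'+DW$ with $W\in H^{s+1}$ and $(D^0)^*F'=0$. The two lemmas give
\begin{equation}\label{sol}
\|F'\|_s\le C\|\cN^0F'\|_{s+1}\le C\|\cN F\|_{s+1}+C\epsilon\|W\|_0+C\epsilon\|F'\|_s .
\end{equation}
Since $F$ is tangential and $\hat\Gamma^l_{XX}=0$,
\[
(\pa_X+1)W_X=-F'_{XX},\qquad(\pa_X+1)W_\alpha=-2F'_{X\alpha}-\pa_\alpha W_X+2\hat\Gamma^l_{X\alpha}W_l .
\]
Here $(\pa_X+1)^{-1}$ is bounded on every Sobolev space and $\hat\Gamma^l_{X\alpha}=O(\epsilon)$. Hence $\|W\|_{s-1}\le C\|F'\|_s$. We absorb the last two terms of \eqref{sol} and conclude that
\begin{equation}\label{ell}
\sup|F|\le C\|F\|_{s-2}\le C\|F'\|_s\le C\|\cN F\|_{s+1}.
\end{equation}

Apply this to $F=e^{-X}h_{\alpha\beta}\,dY^\alpha dY^\beta$. Then $\cN_{\chi_j}F=\eta^{-1}e^{-\tau x}H_j(z)$, where
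\[
H_j(z)=\iint\chi_j(V)\,\vartheta(t/t_0)\,h(\dot\gamma,\dot\gamma)\,dt\,dV
\]
and $\gamma$ has initial data $(z,(\eta\Lambda,\omega))$. The functions $H_j$ are supported in a fixed ball and are bounded in $C^m$, uniformly in $\eta$.

We may take $t_0\ll r$ and $x_0\ll t_0^2$. If $\gamma|_{[-t_0,t_0]}$ meets $K$, it stays in $|z|<r$. It is then a $g$-geodesic, and $\rho$ is strictly concave on it by \eqref{rho}. Let $x=x(z)\le x_0/2$ and let $\tau$ be large. By \eqref{conc}, $\gamma$ is outside $M$ for $t_0/2\le|t|\le t_0$, and it meets $M$ in a single chord on which the first coordinate is at most $x+C/\tau\le x_0$. Therefore
\[
|H_j(z)|\le C\cE(x+C/\tau),\qquad x\le x_0/2,
\]
with $\cE(a)=0$ for $a<0$. The function $\cE$ is nondecreasing, so we can apply \eqref{interp} on half-spaces. The derivatives of $H_j$ of order at most $s+1=m/8$ are thus bounded by $C\cE(x+C/\tau)^{7/8}$ for $x\le x_0/2$. Elsewhere they are bounded by $C$. Insert these bounds in \eqref{ell}. Since $dZ=\eta^{-n-1}dz$, the total loss is $\eta^{-(n+3)/2}\le\tau^n$. \qed

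\section{Proof of Theorems~\ref{thm1} and \ref{thm2} for $n\ge3$}\label{s4}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\varphi_0(x)$ be smooth, equal to $1$ for $x\le x_0$ and to $0$ for $x\ge2x_0$. Set
\[
h=\varphi_0(x)\Big(f-\sum_{j\le m}\rho^jf_j/j!\Big)\ \text{ in } M,\qquad h=0\ \text{ elsewhere}.
\]
This tensor is tangential and bounded in $C^m(\R^n)$. By Lemma~\ref{jets}, $f-h=\delta^+$ in $C^1(M\cap\{x\le x_0\})$. Define
\[
S(a)=\sup_{x\le a}|h|,\qquad\cM(\tau)=\sup e^{-\tau x}|h|=\sup_{a\ge0}e^{-\tau a}S(a).
\]
Since $h=0$ for $x<0$, we have $S(a)\le Ca^m$, and so
\begin{equation}\label{flat}
\cM(\tau)\le C\tau^{-m}.
\end{equation}

Lemma~\ref{quad} and \eqref{interp} on $\{x\le a\}$ give $\cE(a)\le CS(a)^{2-2/m}+\delta^+$ for $a\le x_0$. Put $q=3/2$. As $S$ is bounded, $\cE(a)^{7/8}\le C(S(a)^q+\delta^{\mu_1})$ for some $\mu_1>0$. Note that $\sup_ae^{-q\tau a}S(a)^q=\cM(\tau)^q$. Proposition~\ref{lin} with the parameter $q\tau$ therefore gives
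\begin{equation}\label{rec}
\cM(q\tau)\le C\tau^n\big(\cM(\tau)^q+e^{-q\tau x_0/2}+\delta^{\mu_1}\big),\qquad\tau\ge\tau_0 .
\end{equation}

Define $\tau_*$ by $e^{-\tau_*x_0/2}=\delta^{\mu_1}$, and for $L\ge1$ let
\[
b(\tau)=(L\tau)^{2n}\big(\cM(\tau)+e^{-\tau x_0/2}\big).
\]
For $\tau_0\le\tau\le\tau_*/q$, inequality \eqref{rec} implies $b(q\tau)\le CL^{-n}b(\tau)^q$. Fix $L$ so that $CL^{-n}\le1$. By \eqref{flat} and $m>2n$, there is $\tau_1\ge\tau_0$, depending only on $n$ and $A$, with $b(\tau_1)\le e^{-1}$. By induction on $j$,
\[
\cM(\tau)\le b(\tau)\le e^{-\tau/\tau_1}\qquad\text{for }\tau=q^j\tau_1\le\tau_* .
\]
For small $\delta$ the largest such $\tau$ exists and is at least $\tau_*/q$. Thus for $x\le1/(2\tau_1)$,
\[
|h|\le e^{-\tau/(2\tau_1)}\le\delta^{\mu_1/(qx_0\tau_1)} .
\]
Hence $f=\delta^+$ on a fixed half-ball around $p$, and \eqref{interp} gives the same in $C^2$.
\end{proof}

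\begin{proof}[Proof of Theorem~\ref{thm1} for $n\ge3$]
Pull each metric back by its own normal exponential map, using the same coordinates on $\bo$, and dilate. Distances between points close to $p$ depend only on the metric near $p$. So Theorem~\ref{thm2} applies with some large $A$ and shows that the pullbacks agree near $p$. This gives $\psi$.

Suppose that $\tilde g=e^{2u}g$. The induced metrics and second fundamental forms agree, so $u=0$ and $du=0$ on $\bo$ near $p$. Then $d\psi_p$ is the identity and the Christoffel symbols agree at $p$, so $\psi$ has the 2-jet of the identity at $p$. For $n\ge3$ a conformal map is determined by its 2-jet at one point \cite[Chapters~I and~IV]{Ko}. Thus $\psi$ is the identity near $p$.
\end{proof}

\section{Linear analysis on surfaces}\label{s5}

Let $n=2$ and let $\bo$ be strictly convex at $p$. Extend $g$, and let $\Omega$ be the open exterior of $M$. We change notation. Let $z=x+iy$ be an isothermal coordinate centered at $p$, with $g=e^{2\lambda}|dz|^2$ and with $\pa_y$ normal to $\bo$ at $p$, pointing into $M$. Directions are written $\nu=e^{i\theta}$. Geodesics, parameterized by Euclidean length, are the orbits of the flow $\phi_t$ of
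\[
G=\cos\theta\,\pa_x+\sin\theta\,\pa_y+\kappa\,\pa_\theta,\qquad\kappa=\lambda_y\cos\theta-\lambda_x\sin\theta .
\]
This flow preserves $dm=e^\lambda dx\,dy\,d\theta$. After dilating $z$ and multiplying $g$ by a constant, $\lambda$ is as small as we wish in $C^\infty$ on any fixed disc. Let $B$ be the closed unit disc.

A \emph{first integral} is a solution of $Gu=0$. The \emph{modes} $u_j(z)$ of $u$ are its Fourier coefficients in $\theta$, and $G$ shifts modes by $\pm1$. Let $P_+$ and $P_-$ be the projections onto the modes $j\ge0$ and $j<0$. We call $u$ \emph{holomorphic} if $P_-u=0$. We then extend it holomorphically to $|\nu|\le1$, which costs at most one derivative. On such functions $\nu G$ acts as
\[
\Xi=\pa_{\bar z}+\nu^2\pa_z+(\lambda_{\bar z}-\nu^2\lambda_z)\,\nu\pa_\nu .
\]

\subsection{Holomorphic first integrals}
The results of this subsection are essentially known \cite{PU,SaU,BP,BMP}. We prove the version that we need.

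\begin{lemma}\label{solve}
Let $j\in\{0,1,2\}$ and let $\lambda$ be small. For every smooth $H$ on $B\times S^1$ with modes $\ge j-1$, there is $F$ with modes $\ge j$ such that $GF=H$ and $\|F\|_{C^5}\le C\|H\|_{C^9}$. The constant is independent of $\lambda$.
\end{lemma}

\begin{proof}
Extending $H$ and integrating along the flow, we find $F^0$ with $GF^0=H$ and $\|F^0\|_{C^9}\le C\|H\|_{C^9}$. Suppose that $w\in C^6$ is a first integral with $w_l=F^0_l$ on $B$ for $l=j-1,j-2$. Let $F$ be the part of $F^0-w$ with modes $\ge j$. The rest has modes $\le j-3$, so $H-GF$ has modes $\le j-2$. It also has modes $\ge j-1$, so it vanishes.

To find $w$, let $a(z)$ be supported in $|z|\le2R$, and integrate $ae^{il\theta}$ over the orbits in that disc. This gives a first integral. By reversibility all its modes have the parity of $l$, so the two values of $l$ can be treated separately. Let $N_la$ be its $l$-th mode on $B$. Polar coordinates show that $N_l$ has the form in (K), with amplitude depending continuously on $\lambda$. For $\lambda=0$ it is $N^0=2|D|^{-1}$, where $|D|=\sqrt{-\Delta}$.

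Let $E$ be a bounded extension operator on $H^9(B)$ with values supported in $|z|\le2$. Put $Ju=\frac12\varphi(z/R)|D|Eu\in H^8\subset C^6$, where $\varphi=1$ on $B$ and $\supp\varphi\subset2B$. Since $|D|Eu=O(|z|^{-3})\|u\|_{H^9}$ at infinity, $N^0J=\mathrm{Id}+O(R^{-2})$ on $H^9(B)$. Fix $R$ large and then take $\lambda$ small. Then $N_lJ$ has a uniformly bounded inverse, and we take $a=J(N_lJ)^{-1}F^0_l$.
\end{proof}

Let $\beta^0=(z-\nu^2\bar z,\nu)$. Then $G\beta^0=\kappa\pa_\theta\beta^0$ is small and holomorphic. By the lemma there is a pair $\beta=(\beta_1,\beta_2)$ of holomorphic first integrals of class $C^5$ whose extension is close to $\beta^0$ in $C^4(B\times\{|\nu|\le1\})$. Discarding modes of the wrong parity, we make $\beta_1$ even and $\beta_2$ odd in $\nu$.

The forms $d\beta_1,d\beta_2$ are independent and annihilate $\Xi$ and $\pa_{\bar\nu}$. For $|\nu|<1$ these two fields and their conjugates form a frame. So $\beta$ is a local diffeomorphism into $\C^2$ there, and every $C^1$ solution of $\Xi W=\pa_{\bar\nu}W=0$ is locally a holomorphic function of $\beta$.

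The orbits passing near $z=0$ are parameterized by the transversal $(s,\theta)\mapsto(ise^{i\theta},\theta)$. On it,
\begin{equation}\label{trans}
\beta^0=(2ise^{i\theta},\,e^{i\theta}).
\end{equation}

\subsection{Unique continuation}

\begin{proposition}\label{ucp}
Let $w\in C^5(U\times S^1)$ be a first integral, where $U$ is a neighborhood of $0$. If $w$ is holomorphic over $U\cap\Omega$, then it is holomorphic over a neighborhood of $0$.
\end{proposition}

The first step of the proof is a statement of edge-of-the-wedge type. The last one is a form of Hartogs' continuity principle.

\begin{proof}
\emph{Step 1: extension near the tangent directions.} Let
\[
h=a_0(1+\beta_2)(\beta_1^2+\beta_2^2)\,e^{i(a_1\beta_1+a_2\beta_2)} .
\]
For $\beta=\beta^0$, $a_0=\frac12$ and $a_1=a_2=0$, formula \eqref{trans} gives $|h|^2=\cos^2(\theta/2)(1-4s^2)^2$. On $|s|\le\frac14$ this function attains its maximum only at $s=\theta=0$, and the maximum is nondegenerate. For our $\beta$, choose small real $a_1,a_2$ so that this point is still critical for $|h|$, and choose $a_0$ so that $h=1$ there. Shrink $U$. Then $|h|<1$ on $U\times S^1$, except on the orbit through $(z,\nu)=(0,1)$, where $h=1$. By strict convexity that orbit lies over $\Omega\cup\{0\}$. Thus if $\chi\in C_0^\infty(U)$ equals $1$ near $0$, then $|h|\le\varrho_0<1$ over $\supp d\chi\setminus\Omega$.

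Let $H$ be smooth with modes $\ge1$, and solve $GF=H$ by Lemma~\ref{solve} with $j=2$. For integers $l\ge0$,
\[
\int\chi wh^lH\,dm=-\int(G\chi)\,wh^lF\,dm=O(\varrho_0^l)\|H\|_{C^9}.
\]
Indeed, over $\Omega$ the second integrand has only positive modes and contributes nothing. So $P_-(\chi wh^l)$ is $O(\varrho_0^l)$ in $H^{-11}$. It is $O((1+l)^5)$ in $H^5$ because $|h|\le1$. By interpolation it is $O(\varrho_1^l)$ in $H^4\subset C^2$, for some $\varrho_1<1$.

The functions
\[
S_l=hP_-(wh^l)-P_-(wh^{l+1})=P_+(wh^{l+1})-hP_+(wh^l)
\]
are holomorphic, and for $z$ near $0$ their extensions are $O(\varrho_1^l)$ in $C^1$. Hence
\[
W=P_+w+\sum_{l\ge0}h^{-l-1}S_l
\]
converges in $C^1$ for $(z,\nu)$ near $(0,1)$ with $|\nu|\le1$, and is holomorphic in $\nu$. On $|\nu|=1$ the series telescopes and $W=w$. A holomorphic function of $\nu$ vanishing on a boundary arc is zero. Therefore $\Xi W=0$, and over $\Omega$ the function $W$ agrees with the given extension of $w$.

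The same argument applies to $w(z,-\nu)$. So for some $\epsilon>0$, $w$ has a $C^1$ extension $W$ to
\[
\cO=\{|z|<\epsilon,\ |\nu|\le1:\ z\in\Omega\ \text{ or }\ |\nu-1|<\epsilon\ \text{ or }\ |\nu+1|<\epsilon\}.
\]
On $\cO^\circ=\cO\cap\{|\nu|<1\}$ it is locally a holomorphic function of $\beta$.

\emph{Step 2: a family of discs.} For small $z$, $c\in\R$ and $\sigma\ge0$, consider the holomorphic disc
\[
A_{z,c,\sigma}(\nu)=(\beta+ic\sigma\,\pa_x\beta)(z,e^{-\sigma}\nu),\qquad|\nu|\le1 .
\]
We lift its boundary through $\beta$. With real unknowns $(a,b,t,\varrho)$, set
\[
(z',\theta')=\phi_t(z+i\sigma ae^{i\theta},\,\theta+\sigma b),\qquad P=(z',e^{i\theta'-\sigma\varrho}).
\]
Since $G\beta=0$, the function $\mathcal F=\sigma^{-1}\big(\beta(P)-A_{z,c,\sigma}(e^{i\theta})\big)$ is $C^2$ up to $\sigma=0$. For $c=0$ it vanishes at $(a,b,t,\varrho)=(0,0,0,1)$. Let $\pa_\perp=-\sin\theta\,\pa_x+\cos\theta\,\pa_y$. At $\sigma=0$,
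\[
\mathcal F=a\,\pa_\perp\beta+b\,\pa_\theta\beta+i\varrho\,(\pa_\theta\beta)\circ\phi_t-i\pa_\theta\beta-ic\,\pa_x\beta .
\]
The vectors $\pa_\perp\beta,\pa_\theta\beta$ form a complex basis of $\C^2$, and $G\beta=0$ gives
\[
G\pa_\theta\beta=-\pa_\perp\beta-\kappa_\theta\,\pa_\theta\beta,\qquad\pa_x\beta=-\sin\theta\,\pa_\perp\beta-\kappa\cos\theta\,\pa_\theta\beta .
\]
So for $c=\sigma=0$ the differential of $\mathcal F$ in the four unknowns is invertible at $(0,0,0,1)$. The implicit function theorem gives loops $P_{z,c,\sigma}(\theta)$, of class $C^2$ in all variables, with $\beta(P_{z,c,\sigma}(\theta))=A_{z,c,\sigma}(e^{i\theta})$.

Differentiating $\mathcal F=0$ in $c$ and reading off the coefficient of $i\pa_\perp\beta$, we find $t=c\sin\theta+O(c^2)$ at $\sigma=0$. Thus
\begin{equation}\label{loop}
P_{z,c,0}(\theta)=\phi_t(z,\theta)=\big(z+c\sin\theta\,e^{i\theta}+O(c^2),\ \theta+O(c)\big).
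\end{equation}
Fix a small $c_0>0$, and let $(z,c)$ run along the segment from $(-ic_0,0)$ to $(0,-c_0)$. The loops \eqref{loop} then lie in $\cO$. This is clear where $e^{i\theta}$ is within $\epsilon/2$ of $\pm1$. Elsewhere $\sin^2\theta$ is bounded below, so the base point has $y\le-c_0/C$ and $|x|\le Cc_0$. It lies in $\Omega$ because $\bo$ is a graph $y=O(x^2)$.

Since $\cO$ is relatively open, we may continue this path from $(0,-c_0)$ to $(z_1,-c_0)$ for any $z_1$ near $0$. For small $\sigma>0$, the loops $P_{z,c,\sigma}$ along the whole path lie in $\cO^\circ$. The first one bounds the disc $\{-ic_0\}\times\{|\nu|\le e^{-\sigma}\}\subset\cO^\circ$.

\emph{Step 3: continuation.} Fix such a $\sigma$. The loops and the first disc lie in a compact subset of $\cO^\circ$. So $\beta$ has local inverses at their points, with values in $\cO^\circ$, on balls of a fixed radius. Consider the Banach space of continuous maps $A:\{|\nu|\le1\}\to\C^2$ that are holomorphic inside. Around each disc of our path there is a ball of fixed radius in this space on which the boundary of $A$ has a lift $P_A$, given by these local inverses. The moments
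\[
\int_0^{2\pi}W(P_A(\theta))\,e^{ij\theta}\,d\theta,\qquad j\ge1,
\]
are holomorphic functions of $A$ on each ball. For nearby discs of the path they agree on the overlap of the balls. On the first ball they vanish, since the whole of $A$ lifts and $W$ composed with the lift is holomorphic in $\nu$. By the identity theorem they vanish along the path, in particular for $P_{z_1,-c_0,\sigma}$.

As $\sigma\to0$, the function $W(P_{z_1,-c_0,\sigma}(\theta))$ tends uniformly to $w(\phi_t(z_1,\theta))=w(z_1,\theta)$. Hence $P_-w(z_1,\cdot)=0$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and \ref{thm3} for $n=2$}\label{s6}

By \eqref{rho}, a short geodesic near $p$ meets $M$ in at most one chord, possibly a point. Moreover, given a small $t_1>0$, every geodesic starting close enough to $p$ is in $\Omega$ at one of the times $\pm t_1$.

\begin{proof}[Proof of Theorem~\ref{thm3}]
We may take $f$ real. The expansion \eqref{taylor}, for functions and with $\delta=0$, shows inductively that $f$ vanishes to infinite order on $\bo$ near $p$. Extend $f$ by zero and cut it off away from $p$. For $z$ near $0$ put
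\[
u(z,\theta)=-\int_0^t(e^\lambda f)(\phi_{t'}(z,\theta))\,dt',
\]
where $t$ is any small time with $\phi_t(z,\theta)$ over $\Omega$. By hypothesis $u$ does not depend on $t$. So $u$ is smooth, vanishes over $\Omega$, is odd in $\nu$, and solves $Gu=e^\lambda f$.

By Lemma~\ref{solve} there is a holomorphic $F$ with $GF=e^\lambda f$. Proposition~\ref{ucp}, applied to $u-F$, shows that $u$ is holomorphic near $0$. A real, odd, holomorphic function is zero. Hence $f=0$ near $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
This is the layer stripping argument of \cite{UV}. Let $f\not\equiv0$ have vanishing transform. By Theorem~\ref{thm3}, $f=0$ near $\bo$. Let the strictly convex function $\varphi$ attain its maximum over $\supp f$ at $q$. The only possible critical point of $\varphi$ is its unique minimum point, and $\supp f$ is not a point. So $d\varphi(q)\ne0$, and $\{\varphi\le\varphi(q)\}$ is strictly convex at $q$. A geodesic leaving this set never returns to it and reaches $\bo$. Theorem~\ref{thm3} for this set gives $q\notin\supp f$, a contradiction.
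\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1} for $n=2$]
By Lemma~\ref{jets}, in boundary normal coordinates the metrics agree to infinite order on $\bo$ near $p$. Extend them so that they are equal on $\Omega$. Differentiating $d=\tilde d$ shows that chords of $g$ and $\tilde g$ with the same endpoints have the same initial and final directions \cite{Mi}. They also have the same length.

Let $\Psi_t,\tilde\Psi_t$ be the unit speed geodesic flows. For unit vectors $v$ based near $p$, set $\Phi(v)=\tilde\Psi_{-t}\Psi_tv$, where $t$ is any small time with $\Psi_tv$ over $\Omega$. This does not depend on $t$. So $\Phi$ is smooth, is the identity over $\overline\Omega$, conjugates the flows, commutes with $v\mapsto-v$, and preserves the Liouville form.

Choose coordinates as in Section~\ref{s5} for each metric, with the same orientation, and let $\tilde\beta$ be the map constructed there for $\tilde g$. Then $\Phi(0,\theta)=(0,\theta)$, and over $\Omega$ the map $\Phi$ takes fibers to fibers by rotations. So the first integral $\tilde\beta\circ\Phi$ is holomorphic over $\Omega$. By Proposition~\ref{ucp} it is holomorphic near $0$.

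Fix $z$ close to $0$. Let $(\tilde z,\alpha)$ minimize, over a small fixed closed neighborhood of $(0,0)$ in $\C\times\R$, the $L^2(S^1)$ norm of
\[
\Delta(\theta)=\tilde\beta(\Phi(z,\theta))-\tilde\beta(\tilde z,\theta+\alpha).
\]
The derivatives of $\tilde\beta(\tilde z,\cdot+\alpha)$ in the three real parameters are $\epsilon$-close to
\begin{equation}\label{three}
(1-\nu^2,0),\qquad(i(1+\nu^2),0),\qquad(0,i\nu),
\end{equation}
where $\epsilon$ can be made as small as we wish. This parameterization is thus an embedding near $(0,0)$, and $(\tilde z,\alpha)\to0$ as $z\to0$. So the minimum is interior, and the real scalar products of $\Delta$ with the vectors \eqref{three} are $O(\epsilon)\|\Delta\|$.

Both $\Phi(z,\theta)$ and $(\tilde z,\theta+\alpha)$ are close to $(0,\theta)$. Move them along their orbits to the transversal, which does not change $\tilde\beta$. The differential of \eqref{trans} at $(0,\theta)$ is an isomorphism onto $i\nu\R^2$. Hence $|\mathrm{Re}(\bar\nu\Delta)|\le C\epsilon|\Delta|$, and $\Delta(\theta)=0$ only if the two points lie on the same short orbit.

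By holomorphy and parity,
\[
\bar\nu\Delta_1=a_{-1}\nu^{-1}+a_1\nu+a_3\nu^3+\cdots,\qquad\bar\nu\Delta_2=b_0+b_2\nu^2+\cdots .
\]
The norm of $\mathrm{Re}(\bar\nu\Delta)$ controls $a_1+\bar a_{-1}$, $\mathrm{Re}\,b_0$ and the $\ell^2$ norm of the coefficients of index at least $2$. The scalar products with \eqref{three} control $a_1-\bar a_{-1}$ and $\mathrm{Im}\,b_0$. Therefore $\|\Delta\|\le C\epsilon\|\Delta\|$ with an absolute constant, and $\Delta=0$.

We have shown that $\Phi(z,\theta)=\tilde\Psi_{t(\theta)}(\tilde z,\theta+\alpha)$ with $t(\theta)$ small and smooth. The Liouville form vanishes on fibers and is preserved by $\Phi$ and by the flow, so $t'(\theta)=0$. The symmetry $v\mapsto-v$ gives $t(\theta+\pi)=-t(\theta)$, so $t=0$. Thus $\Phi$ maps fibers to fibers and covers a smooth map $\psi$. Since $\Phi$ conjugates the flows, $d\psi(v)=\Phi(v)$ for unit $v$. So $\psi$ is a local isometry, and it is the identity on $\overline\Omega$.

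Finally, return to the original metrics and suppose that they are conformal. Then the isometry is holomorphic in an isothermal coordinate and fixes a boundary arc, so it is the identity.
\end{proof}

\end{document}
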